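\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem*{mainTheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Risk}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bPsi}{\overline{\Psi}}
\newcommand{\Hm}{\dot H^{-\beta}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\argmin}{argmin}

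\title{Exact minimax rates and constants for functions of bounded variation in linear inverse problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Del \'Alamo and Munk determined, up to logarithmic factors, the minimax $L^q$-risk for estimating a bounded function of bounded variation on $[0,1]^d$ in an inverse problem with white noise and degree of ill-posedness $\beta$. We close the logarithmic gap for all $d$, $\beta$ and $q<\infty$. The exact order is $n^{-1/(d+2\beta+2)}$ for $q<q^*=1+2/(d+2\beta)$ and $(\log n/n)^{1/(q(d+2\beta))}$ for $q\ge q^*$, and one total variation estimator without tuning parameters attains it for all $q$. We then find the sharp asymptotic constant for $d\ge2$ and $q\geq q^*$, for a class of operators that contains the identity, the Radon transform and convolutions. It is given by the best constant in a Gagliardo--Nirenberg inequality, which for the identity is the isoperimetric constant. In particular, the minimax mean integrated squared error for denoising bounded images of total variation at most $L$ is asymptotic to $\frac{\sigma L}{2}\sqrt{\log n/(\pi n)}$. For $q<q^*$ and homogeneous operators we prove that the normalized risk converges.
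\end{abstract}

\begin{center}
\textbf{Keywords } Inverse problems \ \ Total variation \ \ Sharp minimax constants \ \ Interpolation inequalities
\end{center}

\tableofcontents

\section{Introduction}

Let $Q=[0,1]^d$, and extend functions on $Q$ by zero to $\R^d$. We want to recover $f\in L^2(Q)$ from
\begin{equation}\label{model}
dY(x)=Tf(x)\,dx+\frac{\sigma}{\sqrt n}\,dW(x),\qquad x\in\mathbb M,
\end{equation}
where $T:L^2(Q)\to L^2(\mathbb M)$ is bounded and linear, $\sigma>0$, and $dW$ is Gaussian white noise on $L^2(\mathbb M)$. The unknown function is assumed to lie in the following class, a standard model for images with edges \cite{ROF}.

\begin{definition}[Functions of bounded variation]
The total variation of $g$ is
\[
|g|_{BV}=\sup\big\{\langle g,\operatorname{div}w\rangle\ :\ w\in C_c^\infty(\R^d;\R^d),\ |w|\le1\big\},
\]
where $|w|$ is the Euclidean norm. For $L,M>0$ we set
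\[
BV_{L,M}=\{g\ :\ \supp g\subseteq Q,\ |g|_{BV}\le L,\ \|g\|_\infty\le M\}.
\]
\end{definition}

For $1\le q<\infty$ we consider the minimax risks
\[
\Risk^{(1)}_{n,q}=\inf_{\hat f}\sup_{f\in BV_{L,M}}\E\|\hat f-f\|_q
\quad\le\quad
\Risk_{n,q}=\inf_{\hat f}\sup_{f\in BV_{L,M}}\big(\E\|\hat f-f\|_q^q\big)^{1/q}.
\]
Let $\beta\ge0$ be the degree of ill-posedness of $T$, and write throughout
\[
\alpha=\beta+\frac d2,\qquad q^*=1+\frac1\alpha .
\]
Del \'Alamo and Munk \cite{AM} proved, for $M=L$ and operators with a wavelet-vaguelette decomposition, that
\begin{equation}\label{old}
c\,n^{-\vartheta}\le \Risk^{(1)}_{n,q}\le C\,n^{-\vartheta}(\log n)^{3-\min\{d,2\}},\qquad
\vartheta=\frac{1}{2\alpha\max\{q,q^*\}} .
\end{equation}
We determine the exact order of the risk in all cases, and its asymptotic constant in a large range of cases.

\subsection{Multiscale total variation estimation}

The estimator of \cite{AM} minimizes $|g|_{BV}$ under a bound on the maximum of the residuals $\langle u_\omega,Tg\rangle-\langle u_\omega,dY\rangle$, where the $u_\omega$ are vaguelettes. Such a bound must let every residual be of size $\sqrt{\log n/n}$, although only a few noise coefficients are that large. We replace the maximum by the Orlicz norm
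\begin{equation}\label{orlicz}
\|x\|_\pi=\inf\Big\{s>0\ :\ \sum_\omega\pi_\omega\exp(x_\omega^2/s^2)\le2\Big\}
\end{equation}
for a suitable probability vector $\pi$, and minimize
\[
|g|_{BV}+\|g\|_\infty+\sqrt n\,\big\|\big(\langle u_\omega,Tg\rangle-\langle u_\omega,dY\rangle\big)_\omega\big\|_\pi .
\]
This is a convex problem that involves none of $L$, $M$, $q$, $\sigma$. The norm \eqref{orlicz} controls the largest residual at the price of a factor $\sqrt{\log n}$, and averages of residuals at no price. Its value on the noise is bounded in probability, whatever the correlations between the coefficients.

\subsection{Main result}

Define
\begin{equation}\label{rate}
r_{n,q}=\begin{cases} n^{-1/(d+2\beta+2)}& \text{for } q<q^*,\\[2pt]
(\log n/n)^{1/(q(d+2\beta))}& \text{for } q\ge q^*.\end{cases}
\end{equation}
For $q\ge q^*$, let $A_q=A_q(d,\beta)$ be the smallest constant such that
\begin{equation}\label{GN}
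\|h\|_q^q\le A_q\,|h|_{BV}\,\|h\|_{\Hm}^{1/\alpha}\,(\osc h)^{q-q^*}
\qquad\text{for all } h\in C_c^\infty(\R^d)\cap\Hm .
\end{equation}
Here $\osc h=\operatorname{ess\,sup}h-\operatorname{ess\,inf}h$, and the last factor is $1$ if $q=q^*$. Both sides scale in the same way under $h\mapsto\lambda h(\cdot/r)$. We will see that $0<A_q<\infty$.

\begin{mainTheorem}[Informal]\quad
\begin{itemize}
\item[a)] Under the assumptions of \cite{AM}, both minimax risks are of exact order $r_{n,q}$, for all $d\ge1$, $\beta\geq0$ and $q\in[1,\infty)$. The estimator above attains this order.
\item[b)] Let $T^*T$ be a Fourier multiplier that behaves like $b^2|\xi|^{-2\beta}$ at infinity, and let $d\ge2$ and $q\ge q^*$. Then, for both risks,
\[
\Risk_{n,q}^q\sim A_q\,L\,(2M)^{q-q^*}\Big(\frac{2\sigma^2\log n}{(d+2\beta)\,b^2\,n}\Big)^{1/(d+2\beta)} .
\]
\item[c)] If the multiplier equals $b^2|\xi|^{-2\beta}$ and $q<q^*$, then $\Risk_{n,q}/r_{n,q}$ converges, and the dependence of the limit on $L$, $M$, $\sigma$ and $b$ is explicit.
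\end{itemize}
\end{mainTheorem}

Thus the lower bound in \eqref{old} has the right order exactly when $q<q^*$, and the upper bound never does. For the identity we compute $A_q$. In the critical case $d=q=2$, part b) then reads
\begin{equation}\label{image}
\inf_{\hat f}\sup_{f\in BV_{L,M}}\E\|\hat f-f\|_2^2\sim\frac{\sigma L}{2}\sqrt{\frac{\log n}{\pi n}} .
\end{equation}

The least favourable functions in b) consist of many small bumps at random positions, each just below the detection threshold. The main work is to show that nothing else, such as an edge or a superposition of many scales, is harder to estimate. We use a shrinkage estimator whose error is essentially a sum of isolated, undetectable bumps, and apply \eqref{GN} to each of them. We must then add up the total variations of bumps at different scales without losing a constant. For this we write $|f|_{BV}$ as the mass of a positive measure on position-scale space, which records where total variation is lost as $f$ is smoothed (Proposition~\ref{prop:diss}).

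\subsection{Related work}

The closest work is \cite{AM}, together with its predecessor \cite{ALM} for $T=id$. From them we take the setting and the plan of combining a multiscale fit with an interpolation inequality, which goes back to Nemirovski \cite{Nem}. The wavelet-vaguelette decomposition is due to Donoho \cite{Don95}, whose exact rates cover $BV$ for $d=1$, $\beta<1/2$ and $q=2$.

Rates of exact order are known in several neighbouring problems. Lepski \cite{Lep} treats Nikolskii classes for $T=id$, which gives the order $r_{n,q}$ for the identity and $q<q^*$. Rates of the form \eqref{rate} appear for bounded Nikolskii classes in density estimation and deconvolution \cite{GL,LW}, with additional logarithms on the boundaries between regimes. Johnstone and Paul \cite{JP} obtain exact orders for inverse problems over Besov bodies in $L^2$. Miller and Hohage \cite{MH} prove rates for Tikhonov regularization with $BV$ and Besov penalties, also under white noise. Away from $q^*$, the orders in part a) are therefore the expected ones. Part a) adds the critical exponent and a single total variation estimator for the whole range. For total variation denoising on the two-dimensional grid, the bounds of \cite{HR,SWT} differ by a logarithmic factor; see \cite{Zhang} for a recent account.

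We know of no earlier sharp minimax constant for $BV$ classes in dimension $d\ge2$. The prototype of part b) is the theorem of Donoho and Johnstone \cite{DJ} on sparse $\ell_p$ balls. Constants given by extremal problems are also familiar from estimation in the supremum norm \cite{Kor,Don94}.

Several of our tools are borrowed. The weak-type estimate \eqref{weak} is a variant of the one of Cohen, Dahmen, Daubechies and DeVore \cite{CDDD}, and the inequality we derive from it is close to that of Ledoux \cite{Led}. We include a short proof. The use of exponential Orlicz norms for Gaussian wavelet coefficients is due to Ciesielski \cite{Cie}. Thresholding a coefficient according to its neighbours appears in \cite{CS}. The compactness argument for Proposition~\ref{prop:local} follows the pattern of profile decompositions \cite{Ger,Jaf}.

\subsection*{\em Organization of the paper}

Section~\ref{sec:results} contains the assumptions, the theorems, their proofs and examples. The deterministic results on which the proofs rest are established in Section~\ref{sec:aux}.

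\section{Results}\label{sec:results}

\subsection{Notation}

\textit{Basic notation.} Constants $C,c>0$ may change from line to line, and may depend on $d,\beta,q,T$ and the wavelets. We put $\eps=\sigma/\sqrt n$, with $n\geq2$. With $\F g(\xi)=\int g(x)\exp(-i\xi\cdot x)\,dx$, let $\|g\|_{\dot H^s}^2=(2\pi)^{-d}\int|\xi|^{2s}|\F g|^2$. The space $\Hm\subseteq H^{-\beta}$ consists of the real tempered distributions with $\F g\in L^2_{\rm loc}$ and $\|g\|_{\Hm}<\infty$.

\medskip\noindent
\textit{Wavelet bases.} Fix an integer $D>\alpha$. Let $\psi^e$, $e\in\{0,1\}^d$, be tensor products of Daubechies wavelets of class $C^D$ with at least $D$ vanishing moments, $\psi^0$ being the scaling function. For $\omega=(j,k,e)$ put $\psi_\omega=2^{jd/2}\psi^e(2^j\cdot-k)$. The letter $j$ denotes the level of $\omega$. Let $\Omega$ be the set of indices with $j\ge0$, $e\ne0$ or with $j=0$, $e=0$, for which $\supp\psi_\omega$ meets $Q$. It has $\asymp2^{jd}$ elements at level $j$. We normalize
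\[
c_\omega(g)=2^{-j\beta}\langle g,\psi_\omega\rangle,\qquad \Psi_\omega=2^{j\beta}\psi_\omega=2^{j\alpha}\psi^e(2^j\cdot-k),
\]
so that $g=\sum_{\Omega}c_\omega(g)\Psi_\omega$ for $g\in L^2(Q)$. Finally,
\[
j_0=\Big\lfloor\frac{\log_2n}{2\alpha+2}\Big\rfloor,\qquad J=\Big\lceil\frac{\log_2 n}{2\alpha}\Big\rceil,\qquad \Omega_n=\{\omega\in\Omega:j\le J\}.
\]

\medskip\noindent
\textit{Mean oscillations.} For $a\ge1$, let $I_\omega^a$ be the open cube with centre $2^{-j}k$ and side $a2^{-j}$, and put
\[
o^a_\omega(g)=2^{j(d-\alpha)}\inf_{y\in\R}\int_{I^a_\omega}|g-y| .
\]
Fix $a_0\geq2$ so large that $I_\omega^{a_0}\supseteq\supp\psi_\omega$ for all $\omega$, and $I^{a_0}_\omega\supseteq Q$ for $\omega\in\Omega$ of level $0$. Let $\bPsi_\omega=2^{j\alpha}\mathbf 1_{I_\omega^{a_0}}$, so that $|\Psi_\omega|\le C\bPsi_\omega$. For $g$ supported in $Q$ and $\omega\in\Omega$ we have
\begin{equation}\label{coef}
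|c_\omega(g)|\le C\,o_\omega^{a_0}(g)\le C\,2^{-j\alpha}\|g\|_\infty,\qquad
\sum_{\omega\text{ of level }j}|c_\omega(g)|\le C\,2^{j(d-1-\alpha)}|g|_{BV}.
\end{equation}
The first inequality uses $\int\psi^e=0$ if $e\neq0$, and that $0$ is a median of $g$ on $I_\omega^{a_0}$ if $e=0$. The last one follows from the Poincar\'e inequality on cubes.

\medskip\noindent
\textit{Position-scale space.} We equip $\HH=\R^d\times(0,\infty)$ with the hyperbolic metric $(dx^2+dy^2)/y^2$, which is invariant under dilations and under translations in $x$. The closed ball $B(z,\rho)$ around $z=(x,y)$ projects onto the Euclidean ball with centre $x$ and radius $y\sinh\rho$. Its lowest point has height $y\exp(-\rho)$. To $\omega$ we attach the point $z_\omega=(2^{-j}k,2^{-j})$. Moving first vertically and then horizontally shows that
\begin{equation}\label{hyp}
\dist(z_\omega,z_{\omega'})\le|j-j'|\log2+C\qquad\text{if } I^{a_0}_\omega\cap I^{a_0}_{\omega'}\ne\emptyset .
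\end{equation}

\subsection{Main results}

\begin{assumption}\label{ass1}
There is $c_T>0$ such that $|c_\omega(g)|\le c_T\|Tg\|_2$ for all $g\in L^2(Q)$ and $\omega\in\Omega$.
\end{assumption}

By the Riesz representation theorem, this is equivalent to the existence of $u_\omega\in L^2(\mathbb M)$ with $\|u_\omega\|_2\le c_T$ and $\langle u_\omega,Tg\rangle=c_\omega(g)$ for all $g\in L^2(Q)$. It therefore follows from Assumption~1 of \cite{AM}. For the lower bound we use the same condition as \cite{AM}.

\begin{assumption}\label{ass2}
We have $\|T\psi_\omega\|_2\le C2^{-j\beta}$ for all $\omega\in\Omega$ with $\supp\psi_\omega\subseteq Q$.
\end{assumption}

\begin{definition}
Let $\pi$ be the probability vector on $\Omega_n$ with $\pi_\omega$ proportional to $2^{-jd-|j-j_0|}$. The \emph{Orlicz total variation estimator} is any measurable choice of
\begin{equation}\label{est1}
\hat f_n\in\argmin_{\supp g\subseteq Q}\ |g|_{BV}+\|g\|_\infty+\sqrt n\,\big\|\big(\langle u_\omega,Tg\rangle-\langle u_\omega,dY\rangle\big)_{\omega\in\Omega_n}\big\|_\pi .
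\end{equation}
\end{definition}

The objective is lower semicontinuous with compact sublevel sets in $L^2(Q)$, and it depends continuously on finitely many observations. Hence measurable minimizers exist.

\begin{theorem}\label{thm1}
Let Assumption~\ref{ass1} hold. For every $n\ge2$ there is a random variable $Z\geq0$, depending only on the noise, with $\Prob(Z>c_Ts)\le\sqrt2\cdot2^{-s^2/4}$ for $s\ge2$, such that
\[
\|\hat f_n-f\|_q\le C\,(L+M+\sigma Z)\,r_{n,q}
\]
for all $L,M>0$, $f\in BV_{L,M}$ and $q\in[1,\infty)$. In particular, $\Risk_{n,q}\le C(L+M+\sigma)\,r_{n,q}$.
\end{theorem}

\begin{theorem}\label{thm2}
Let Assumption~\ref{ass2} hold. Then $\liminf_n\Risk^{(1)}_{n,q}/r_{n,q}>0$ for all $L,M>0$ and $q\in[1,\infty)$.
\end{theorem}

Assumptions~\ref{ass1} and~\ref{ass2} describe $T$ only up to constants, so a sharp constant requires more information.

\begin{assumption}\label{ass3}
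For $g\in L^2(Q)$ we have $\|Tg\|_2^2=(2\pi)^{-d}\int\mu\,|\F g|^2$, where
\[
c\,(1+|\xi|)^{-2\beta}\le\mu(\xi)\le C|\xi|^{-2\beta}\qquad\text{and}\qquad \lim_{|\xi|\to\infty}|\xi|^{2\beta}\mu(\xi)=b^2>0 .
\]
\end{assumption}

Under Assumption~\ref{ass3}, for each $\varphi\in H^\beta$ there is a unique $u(\varphi)$ in the closure of the range of $T$ such that $\langle u(\varphi),Tg\rangle=\langle\varphi,g\rangle$ for all $g\in L^2(Q)$. It is linear in $\varphi$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{uphi}
\|u(\varphi)\|_2^2\le(2\pi)^{-d}\int|\F\varphi|^2/\mu .
\end{equation}
So Assumption~\ref{ass1} holds with $u_\omega=u(2^{-j\beta}\psi_\omega)$. Assumption~\ref{ass2} holds by the vanishing moments.

For $z=(x,y)\in\HH$ and $\rho\ge0$, let $\T(z,\rho)$ be the set of $\varphi\in H^D(\R^d)$ that vanish outside the Euclidean ball with centre $x$ and radius $y\sinh\rho$ and satisfy
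\[
\int\varphi=0,\qquad\|\varphi\|_{\dot H^\beta}\le1,\qquad \big(y\exp(-\rho)\big)^{D-\beta}\|\varphi\|_{\dot H^D}\le1 .
\]
By the description of hyperbolic balls,
\begin{equation}\label{nest}
\T(z,\rho)\subseteq\T(z',\rho')\qquad\text{if }\rho'\geq\rho+\dist(z,z').
\end{equation}
We define the local test statistic and the threshold
\[
\hat S(z,\rho)=\sup_{\varphi\in\T(z,\rho)}\langle u(\varphi),dY\rangle,\qquad t_n=\frac\sigma b\sqrt{\frac{\log n}{\alpha n}} .
\]
We use a version of the process $\varphi\mapsto\langle u(\varphi),dY\rangle$ that is continuous on these sets; see the proof of Lemma~\ref{lem:noise}.

\begin{definition}
Let $m\in\mathbb N$. For $\omega\in\Omega_n$ with $e\ne0$ put
\[
\rho_\omega=\inf\{\rho\ge0:\hat S(z_\omega,\rho)>(1+2/m)\,t_n\},\qquad\theta_\omega=\min\{1,(\rho_\omega/m-1)_+\},
\]
and put $\theta_\omega=0$ if $e=0$. The \emph{neighbourhood shrinkage estimator} is
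\[
\tilde f_{n,m}=\sum_{\omega\in\Omega_n}(1-\theta_\omega)\langle u_\omega,dY\rangle\,\Psi_\omega .
\]
\end{definition}

A coefficient is kept if signal is detected within distance $m$, and it is discarded if none is detected within distance $2m$. The estimator does not depend on $L$, $M$ or $q$.

\begin{theorem}\label{thm3}
Let Assumption~\ref{ass3} hold, and let $L,M>0$ and $q\in[q^*,\infty)$.
\begin{itemize}
\item[a)] In every dimension,
\[
\limsup_{m\to\infty}\ \limsup_{n\to\infty}\ t_n^{-1/\alpha}\sup_{f\in BV_{L,M}}\E\|\tilde f_{n,m}-f\|_q^q\le A_qL(2M)^{q-q^*}.
\]
\item[b)] If $d\ge2$, or if $d=1$ and $q=q^*$, then as $n\to\infty$
\[
\big(\Risk^{(1)}_{n,q}\big)^q\sim\Risk_{n,q}^q\sim A_q\,L\,(2M)^{q-q^*}\,t_n^{1/\alpha}.
\]
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm4}
Let Assumption~\ref{ass3} hold with $\mu(\xi)=b^2|\xi|^{-2\beta}$, and let $1\le q<q^*$. There is a constant $A_q'\in(0,\infty)$, depending only on $d,\beta,q$, such that for all $L,M>0$
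\[
\Risk_{n,q}\sim A'_q\Big(\frac{\sigma L^\alpha}{b\sqrt n}\Big)^{1/(\alpha+1)} .
\]
\end{theorem}

\begin{remark}
Some questions remain open. We have no closed formula for $A'_q$, nor for $A_q$ when $\beta>0$. For $d=1$ and $q>q^*$ we obtain the exact order, but only an upper bound on the constant. We do not claim that the estimator \eqref{est1} attains the sharp constant.
\end{remark}

\subsection{Proofs of the main theorems}

\subsubsection{Proof of Theorem~\ref{thm1}}

Both upper bounds rely on the following interpolation result, which is proved in Section~\ref{sec:aux}.

\begin{proposition}\label{prop:int}
Let $g\in BV_{L,M}$, $q\ge q^*$, $\tau>0$ and $a\ge1$. Put $\Gamma=LM^{q-q^*}\tau^{1/\alpha}$. With all sums taken over $\omega\in\Omega$,
\begin{itemize}
\item[a)] $\big\|\tau\sum_{o^a_\omega(g)>\tau}\bPsi_\omega\big\|_q^q\le C_a\Gamma$;
\item[b)] $\big\|\tau\sum_{|c_\omega(g)|>\tau}\bPsi_\omega\big\|_q^q\le C\,\Gamma$ \ and \ $\big\|\sum_{|c_\omega(g)|\le\tau}|c_\omega(g)|\,\bPsi_\omega\big\|_q^q\le C\,\Gamma$.
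\end{itemize}
\end{proposition}

This shows that $A_q<\infty$: move the support of $h$ into $Q$ by a dilation and a translation, and take $\tau=C\|h\|_{\Hm}\geq\sup_\omega|c_\omega(h)|$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\zeta_\omega=\langle u_\omega,dW\rangle$ and $Z=\|(\zeta_\omega)_{\omega\in\Omega_n}\|_\pi$. If $Z>c_Ts$ with $s\ge2$, then Jensen's inequality gives
\[
\sum_\omega\pi_\omega\exp\frac{\zeta_\omega^2}{4c_T^2}\ge\Big(\sum_\omega\pi_\omega\exp\frac{\zeta_\omega^2}{s^2c_T^2}\Big)^{s^2/4}>2^{s^2/4}.
\]
The left-hand side has expectation at most $\sqrt2$, so Markov's inequality gives the tail bound.

The objective in \eqref{est1} is at most $L+M+\sigma Z$ at $g=f$. By the triangle inequality, $h=(\hat f_n-f)/(2(L+M+\sigma Z))$ satisfies
\[
h\in BV_{1,1},\qquad \sum_{\omega\in\Omega_n}\pi_\omega\exp(x_\omega^2)\le2,\qquad\text{where } x_\omega=\sqrt n\,c_\omega(h).
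\]
It remains to show that $\|h\|_q\le Cr_{n,q}$. Note that $\pi_\omega\asymp2^{-jd-|j-j_0|}$.

Let $q\ge q^*$. For $j\le J$ we have $x_\omega^2\le\log(2/\pi_\omega)\le C\log n$, and for $j>J$ we have $|c_\omega(h)|\le Cn^{-1/2}$ by \eqref{coef}. Proposition~\ref{prop:int}\,b) with $\tau=C\sqrt{\log n/n}$ gives the claim.

Let $q<q^*$, and let $h_j$ be the part of the wavelet series of $h$ at level $j$. Since the supports have bounded overlap,
\begin{equation}\label{level}
\|h_j\|_q^q\le C\,2^{j\alpha q}\,2^{-jd}\sum_{\text{level }j}|c_\omega(h)|^q .
\end{equation}
By \eqref{coef} this is at most $C2^{-j}$. So the levels $j>J$ contribute at most $Cn^{-1/(2\alpha q)}\le Cr_{n,q}$.

For $j\le J$ put $l=j-j_0$. The Orlicz bound and \eqref{coef} give
\[
2^{-jd}\sum_{\text{level }j}\exp(x_\omega^2)\le C2^{|l|},\qquad 2^{-jd}\sum_{\text{level }j}|x_\omega|\le C2^{-(\alpha+1)l}.
\]
For $s\ge1$ and $x\in\R$ we have $|x|^q\le s^q\min\{1,|x|\}+C\exp(x^2-s^2/2)$. The choice $s^2=2(\alpha+2)(1+|l|)$ yields
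\[
2^{-jd}\sum_{\text{level }j}|x_\omega|^q\le C(1+|l|)^{q/2}\,2^{-(\alpha+1)l_+}.
\]
Since $n^{-1/2}2^{j_0\alpha}\asymp r_{n,q}$, we obtain from \eqref{level} that
\[
\|h_j\|_q\le Cr_{n,q}\,(1+|l|)^{1/2}\,2^{\alpha l-(\alpha+1)l_+/q}.
\]
This is summable over $l\in\Z$, because $q<q^*$ means $\alpha<(\alpha+1)/q$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm2}}

The next lemma gives all our lower bounds for $\Risk^{(1)}_{n,q}$. It is a strong converse argument for list decoding, and it does not require the images of the bumps to be orthogonal.

\begin{lemma}\label{lem:low}
Let $h_{i,l}$, for $1\le i\le P$ and $1\le l\le N$, have disjoint supports in $Q$, with $\|h_{i,l}\|_q=\Delta>0$ and $\|Th_{i,l}\|_2\le\eps s$. Suppose that $f_0+\sum_ih_{i,l_i}\in BV_{L,M}$ for all $(l_1,\dots,l_P)$. Then for $\eta\in(0,1)$ and $v>0$,
\[
\Risk^{(1)}_{n,q}\ge(1-\eta)(1-p)\,\Delta P^{1/q},\qquad p=\frac{1+\eta^{-q}}N\exp\Big(\frac{s^2}2+vs\Big)+\exp\Big(-\frac{v^2}2\Big).
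\]
\end{lemma}

\begin{proof}
Draw the $l_i$ independently and uniformly, and let $\hat f$ be any estimator. Put $U_i=\bigcup_l\supp h_{i,l}$, and call $i$ bad if $\|\hat f-f\|_{L^q(U_i)}\ge(1-\eta)\Delta$. Define the list
\[
\mathcal L_i=\{l:\|\hat f-f_0\|_{L^q(\supp h_{i,l})}>\eta\Delta\}.
\]
If $l_i\notin\mathcal L_i$, then $i$ is bad by the triangle inequality. If $\#\mathcal L_i>1+\eta^{-q}$, then $i$ is bad because of the error on the supports with $l\ne l_i$.

Condition on all $l_{i'}$ with $i'\ne i$. Let $\Prob_l$ be the law of the data when $l_i=l$, and let $\Prob_0$ be the law with the $i$-th bump removed. Under $\Prob_l$, the variable $\log(d\Prob_l/d\Prob_0)$ is normal with mean $s_l^2/2$ and variance $s_l^2$ for some $s_l\le s$. Thus every event $E$ satisfies
\[
\Prob_l(E)\le\exp(s^2/2+vs)\,\Prob_0(E)+\exp(-v^2/2).
\]
Apply this to $E=\{l\in\mathcal L_i,\ \#\mathcal L_i\le1+\eta^{-q}\}$ and average over $l$. It follows that $i$ is bad with probability at least $1-p$. If $X\in[0,1]$ is the fraction of bad indices, then $\|\hat f-f\|_q\ge(1-\eta)\Delta(PX)^{1/q}\ge(1-\eta)\Delta P^{1/q}X$. Now take expectations.
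\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Here constants may depend on $L,M,\sigma$. For large $j$, the cube $Q$ contains at least $c2^{jd}$ disjoint supports of bumps $\lambda\psi^e(2^j\cdot-k)$ with a fixed $e\ne0$. Such a bump has total variation $C\lambda2^{-j(d-1)}$, and Lemma~\ref{lem:low} applies with $\Delta=c\lambda2^{-jd/q}$ and $s=C\lambda\sqrt n\,2^{-j\alpha}$. We take $f_0=0$, $\eta=1/2$, $v=2$ and a small constant $\lambda_0>0$.

For $q<q^*$, let $j=j_0$ and $\lambda=\lambda_02^{-j}$. Let $N$ be a large constant and $P\asymp2^{jd}$. The alternatives lie in $BV_{L,M}$, and $s\le1$, so $p\le1/2$. The lower bound is $c2^{-j_0}\asymp r_{n,q}$.

For $q\ge q^*$, let $2^{j\alpha}\asymp\sqrt{n/\log n}$, $\lambda=\lambda_0$, $P=2^{j(d-1)}$ and $N\asymp2^j$. The alternatives lie in $BV_{L,M}$, and $s^2\le\log N$, so $p\le1/2$ for large $n$. The lower bound is $c2^{-j/q}\asymp r_{n,q}$.
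\end{proof}

\subsubsection{Proof of Theorem~\ref{thm3}}

Dividing $T$ and $\sigma$ by $b$, we assume that $b=1$. We write $t=t_n$, so that $(t/\eps)^2=\alpha^{-1}\log n$. Define
\[
S_f(z,\rho)=\sup_{\varphi\in\T(z,\rho)}\langle\varphi,f\rangle,\qquad\Xi(z,\rho)=\sup_{\varphi\in\T(z,\rho)}\langle u(\varphi),dW\rangle .
\]
The sets $\T$ are symmetric, so $|\hat S-S_f|\le\eps\,\Xi$. There is a constant $\rho_0$ such that a fixed multiple of $2^{-j\beta}\psi_\omega$ lies in $\T(z_\omega,\rho_0)$ whenever $e\ne0$. For such $\omega$, with $\zeta_\omega=\langle u_\omega,dW\rangle$,
\begin{equation}\label{dom}
|c_\omega(f)|\le CS_f(z_\omega,\rho_0),\qquad|\zeta_\omega|\le C\,\Xi(z_\omega,\rho_0).
\end{equation}

\begin{lemma}\label{lem:noise}
Fix $\rho>0$. There are constants $a$, $C_\rho$ and numbers $v_j\le C_\rho$ with $\limsup_{j\to\infty}v_j\le1$ such that, for $\omega\in\Omega$ and $s>0$,
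\[
S_f(z_\omega,\rho)\le C_\rho\,o_\omega^a(f),\qquad\Prob\big(\Xi(z_\omega,\rho)>C_\rho+s\big)\le\exp\big(-s^2/(2v_j)\big).
\]
\end{lemma}

\begin{proof}
The elements of $\T(z_\omega,\rho)$ are $\varphi=2^{j(d/2-\beta)}\varphi_0(2^j\cdot-k)$ with $\varphi_0\in\T((0,1),\rho)$. The functions $\varphi_0$ have mean zero, are supported in a fixed ball $V$, and are bounded in $H^D$ and hence in $L^\infty$. This gives the first claim. By \eqref{uphi},
\[
\|u(\varphi)\|_2^2\le(2\pi)^{-d}\int\frac{|\F\varphi_0(\xi)|^2}{2^{2j\beta}\mu(2^j\xi)}\,d\xi\le C\|\varphi_0\|_{H^\beta}^2 .
\]
Since $D-\beta>d/2$, the embedding of $H^D$ into $H^\beta$ is Hilbert--Schmidt on functions supported in $V$. So the process has a version that is continuous in $\varphi_0\in H^D$, and $\E\,\Xi\le C_\rho$.

Given $\delta>0$, the weight in the integral is at most $(1+\delta)|\xi|^{2\beta}$ for $|\xi|\ge C_\delta2^{-j}$. The remaining region contributes $o(1)$ as $j\to\infty$, since $\|\F\varphi_0\|_\infty\le C_\rho$. Thus the maximal variance at level $j$ is at most $1+o(1)$. The Borell--Sudakov--Tsirelson inequality (see \cite[Ch.~2]{GN}) completes the proof.
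\end{proof}

We now distribute the total variation over $\HH$. Fix an even probability density $\kappa\in C_c^\infty(\R^d)$. For $j\in\Z$ put $\kappa_j=2^{jd}\kappa(2^j\cdot)$ and $\Phi_j=\kappa_j*\kappa_{j+1}*\cdots$. Then $\Phi_j=2^{jd}\Phi_0(2^j\cdot)$ is a probability density in $C_c^\infty$, and $\Phi_j=\kappa_j*\Phi_{j+1}$. For any distribution $g$, the function
\[
\D_jg=\kappa_j*|\nabla\Phi_{j+1}*g|-|\nabla\Phi_j*g|
\]
is therefore nonnegative. We define a measure on $\HH$ by
\[
\D_g(B)=\sum_{j\in\Z}\int\mathbf 1_B(x,2^{-j})\,\D_jg(x)\,dx .
\]
The next two propositions are proved in Section~\ref{sec:aux}.

\begin{proposition}\label{prop:diss}
If $|g|_{BV}<\infty$, then $\D_g(\HH)\le|g|_{BV}$. If $g\in\Hm$, then $|g|_{BV}\le\D_g(\HH)$.
\end{proposition}

The second proposition says that a large coefficient at an undetectable place belongs to an isolated bump, which obeys \eqref{GN} with $\D_f$ in place of the total variation. In its statement, indices range over all $(j,k,e)$ with $j\in\Z$ and $e\ne0$.

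\begin{proposition}\label{prop:local}
For all $q\geq q^*$, $\eta\in(0,1)$ and $K_*\ge1$ there are $K^*$ and $m_0$ with the following property. Let $m\ge m_0$, $t>0$ and $\|f\|_\infty\le M$. Call $\omega'$ \emph{large} if $|c_{\omega'}(f)|>\eta t$. If $\omega$ is large and $S_f(z_\omega,m)\le(1+3/m)t$, then there is $K\in[K_*,K^*]$ such that, with $B=B(z_\omega,K)$:
\begin{itemize}
\item[a)] no large $\omega'$ has $K<\dist(z_{\omega'},z_\omega)\le4K$;
\item[b)] the functions
\[
G_B=\sum_{z_{\omega'}\in B,\ \omega'\text{ large}}c_{\omega'}(f)\Psi_{\omega'},\qquad F_B=\sum_{z_{\omega'}\in B,\ \omega'\text{ not large}}|c_{\omega'}(f)\Psi_{\omega'}|
\]
satisfy
\[
\|G_B\|_q\le\Big((A_q+\eta)(2M)^{q-q^*}t^{1/\alpha}\,\D_f(B)\Big)^{1/q}+\|F_B\|_q .
\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of part a) of Theorem~\ref{thm3}]
Fix $\eta$ and $K_*$, take $K^*$ and $m_0$ from Proposition~\ref{prop:local}, and fix $m\ge\max\{m_0,K^*+\rho_0\}$. Constants may now depend on $L,M,\sigma$. Dependence on $\eta$ or $m$ is shown by subscripts, and $o(\cdot)$ refers to $n\to\infty$, uniformly in $f\in BV_{L,M}$.

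Write $c_\omega=c_\omega(f)$, $\Xi_\omega=\Xi(z_\omega,2m)$ and $\gamma=t^{1/(\alpha q)}$. Setting $\theta_\omega=1$ for $j>J$, we have
\begin{equation}\label{split}
\tilde f_{n,m}-f=\eps\sum_{\omega\in\Omega_n}(1-\theta_\omega)\zeta_\omega\Psi_\omega-\sum_{\omega\in\Omega}\theta_\omega c_\omega\Psi_\omega .
\end{equation}
We estimate both sums in the norm $\|X\|_*=(\E\|X\|_q^q)^{1/q}$. We use two simple facts. By Minkowski's inequality, $\|\sum X_\omega\bPsi_\omega\|_*\le\|\sum(\E|X_\omega|^q)^{1/q}\bPsi_\omega\|_q$. Moreover, $\|\sum_{\omega\in\Omega,\,j\le j'}\bPsi_\omega\|_q\le C2^{j'\alpha}$.

\medskip\noindent
\textbf{Step 1: the noise.} The levels $j\le j_0$ contribute at most $C\eps2^{j_0\alpha}\le Cn^{-1/(2\alpha+2)}=o(\gamma)$. Consider the deterministic set
\[
E=\{\omega\in\Omega_n:e\ne0,\ S_f(z_\omega,2m)>t/m\}.
\]
By Lemma~\ref{lem:noise} and Proposition~\ref{prop:int}\,a),
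\begin{equation}\label{Eset}
\Big\|\eps\sum_{\omega\in E}\Xi_\omega\bPsi_\omega\Big\|_*\le C_m\frac\eps t\Big\|t\sum_{\omega\in E}\bPsi_\omega\Big\|_q\le C_m\frac\eps t\,\gamma=o(\gamma).
\end{equation}
In view of \eqref{dom}, this bounds the contribution of $E$.

Now let $\omega\notin E$ and $j_0<j\leq J$. If $\theta_\omega<1$, then $\hat S(z_\omega,2m)>(1+2/m)t$, and hence $\eps\,\Xi_\omega>(1+1/m)t$. Since $(t/\eps)^2=\alpha^{-1}\log n$, Lemma~\ref{lem:noise} gives for large $n$
\[
\E\big[\Xi_\omega^q\,\mathbf 1\{\eps\,\Xi_\omega>(1+1/m)t\}\big]\le n^{-(1+1/m)/(2\alpha)} .
\]
As $\eps2^{J\alpha}\le C$, these indices contribute at most $Cn^{-(1+1/m)/(2\alpha q)}=o(\gamma)$. So the first sum in \eqref{split} is $o(\gamma)$.

\medskip\noindent
\textbf{Step 2: negligible parts of the bias.} Let $\Lambda=\{\omega\in\Omega:e\ne0,\ |c_\omega|>\eta t\}$. By \eqref{coef}, $\Lambda\subseteq\Omega_n$ for large $n$. Put
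\[
F=\sum_{\omega\in\Omega,\ |c_\omega|\le\eta t}|c_\omega\Psi_\omega|,\qquad U=t\sum_{\omega\in\Lambda}\bPsi_\omega .
\]
Proposition~\ref{prop:int}\,b) gives
\begin{equation}\label{FU}
\|F\|_q\le C\eta^{1/(\alpha q)}\gamma,\qquad\|U\|_q\le C_\eta\gamma .
\end{equation}
The indices outside $\Lambda$ contribute at most $\|F\|_q$ to the second sum in \eqref{split}.

Call $\omega\in\Lambda$ \emph{quiet} if $S_f(z_\omega,m)\le(1+3/m)t$. Suppose that $\omega\in\Lambda$ is not quiet, so that $\omega\in E$. If $\theta_\omega>0$, then $S_f(z_\omega,m)\le(1+2/m)t+\eps\,\Xi_\omega$, which forces $t<m\eps\,\Xi_\omega$. By \eqref{dom}, $\theta_\omega|c_\omega|\le C_m\eps\,\Xi_\omega$. So any set of such indices contributes $o(\gamma)$, by \eqref{Eset}.

Quiet indices satisfy $|c_\omega|\le Ct$. Any set of quiet indices with $j\le j_0/2$ thus contributes at most $Ct2^{j_0\alpha/2}=o(\gamma)$.

\medskip\noindent
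\textbf{Step 3: covering by isolated bumps.} To each quiet $\omega$ with $j>j_0/2$, Proposition~\ref{prop:local} assigns a radius $K_\omega$. For large $n$, the ball $B(z_\omega,K_\omega)$ contains only indices of positive level. Go through these $\omega$ in order of decreasing radius, and select the ball of $\omega$ unless $z_\omega$ lies in a ball selected earlier.

The selected balls $B_i=B(z_{\omega_i},K_i)$ cover all quiet indices with $j>j_0/2$. If $i<i'$, then $\dist(z_{\omega_i},z_{\omega_{i'}})>4K_i\ge4K_{i'}$ by Proposition~\ref{prop:local}\,a). Distinct balls are therefore at distance more than $2K_*$ from each other.

Let $\Lambda'$ be the set of $\omega\in\Lambda$ with $z_\omega\in\bigcup_iB_i$. By Step 2, $\Lambda\setminus\Lambda'$ contributes $o(\gamma)$. For $\omega\in\Lambda'$ with $z_\omega\in B_i$, the inclusion \eqref{nest} has two consequences. First, $|c_\omega|\le Ct$, by \eqref{dom} and $m\ge K^*+\rho_0$. Second, $\rho_\omega$ and $\rho_{\omega_i}$ differ by at most $K^*$, so $|\theta_\omega-\theta_{\omega_i}|\le K^*/m$. Hence
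\[
\Big|\sum_{\omega\in\Lambda'}\theta_\omega c_\omega\Psi_\omega\Big|\le\sum_i|G_{B_i}|+C\frac{K^*}m\,U .
\]

Fix $x\in\R^d$. Among the $\omega\in\Lambda'$ with $x\in I_\omega^{a_0}$, take one of highest level $j$, say with $z_\omega\in B_i$. By \eqref{hyp}, those belonging to other balls have level at most $j-(2K_*-C)/\log2$. Together they contribute at most $C\exp(-2\alpha K_*)\,t2^{j\alpha}\le C\exp(-2\alpha K_*)\,U(x)$ at $x$. Therefore
\begin{equation}\label{pointwise}
\Big|\sum_{\omega\in\Lambda'}\theta_\omega c_\omega\Psi_\omega\Big|\le\max_i|G_{B_i}|+C\Big(\frac{K^*}m+\exp(-2\alpha K_*)\Big)U .
\end{equation}

\medskip\noindent
\textbf{Step 4: summation.} The balls are disjoint, so $\sum_i\D_f(B_i)\le L$ by Proposition~\ref{prop:diss}. Also $\sum_iF_{B_i}^q\le F^q$ pointwise. Proposition~\ref{prop:local}\,b) and Minkowski's inequality in $\ell^q$ give
\[
\big\|\max_i|G_{B_i}|\big\|_q\le\Big(\sum_i\|G_{B_i}\|_q^q\Big)^{1/q}\le\big((A_q+\eta)L(2M)^{q-q^*}\big)^{1/q}\gamma+\|F\|_q .
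\]
Together with Steps 1 and 2, \eqref{FU} and \eqref{pointwise}, this yields
\begin{multline*}
\limsup_{n\to\infty}\ \sup_{f\in BV_{L,M}}\frac{\|\tilde f_{n,m}-f\|_*}{\gamma}\le\big((A_q+\eta)L(2M)^{q-q^*}\big)^{1/q}\\+C\eta^{1/(\alpha q)}+C_\eta\Big(\frac{K^*}m+\exp(-2\alpha K_*)\Big).
\end{multline*}
Let $m\to\infty$, then $K_*\to\infty$, and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of part b) of Theorem~\ref{thm3}]
By part a), it suffices to bound $\Risk^{(1)}_{n,q}$ from below. Let $d\geq2$ and let $\delta>0$ be small. By the scaling invariance of \eqref{GN}, there is $h\in C_c^\infty$ with
\[
\|h\|_{\Hm}=1,\qquad\osc h=2M,\qquad\|h\|_q^q\ge(A_q-\delta)\,|h|_{BV}(2M)^{q-q^*}.
\]
Choose a cube $Q'\subseteq Q$ of perimeter at most $\delta L/M$, and put $f_0=(-M-\inf h)\mathbf 1_{Q'}$. Then $\|f_0\|_\infty\le M$ and $|f_0|_{BV}\le\delta L$.

Let $r=((1-\delta)t)^{1/\alpha}$ and $P=\lfloor(1-\delta)L/(r^{d-1}|h|_{BV})\rfloor$. We can place $PN$ translates of $h(\cdot/r)$ with disjoint supports in $Q'$, where $N\asymp1/r$. Adding any $P$ of them to $f_0$ gives an element of $BV_{L,M}$. By dominated convergence,
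\[
\|Th(\cdot/r)\|_2^2=r^{2\alpha}(2\pi)^{-d}\int r^{-2\beta}\mu(\xi/r)\,|\F h(\xi)|^2\,d\xi\sim r^{2\alpha}.
\]
So Lemma~\ref{lem:low} applies with
\[
\frac{s^2}2\sim(1-\delta)^2\,\frac{\log n}{2\alpha}\sim(1-\delta)^2\log N .
\]
For $\eta=\delta$ and $v=(\log n)^{1/4}$ we get $p\to0$. Moreover,
\[
\Delta^qP=r^d\|h\|_q^q\,P\ge(1-\delta-o(1))\,(A_q-\delta)\,L(2M)^{q-q^*}\,r .
\]
Letting $\delta\to0$ proves the claim.

If $d=1$ and $q=q^*$, we normalize $h$ instead by $\|h\|_{\Hm}=1$, $\|h\|_\infty\le M$ and $|h|_{BV}\le\delta L$. We take $f_0=0$, $Q'=Q$ and $P=\lfloor L/|h|_{BV}\rfloor\ge(1-\delta)L/|h|_{BV}$. The rest of the argument is unchanged.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm4}}

\begin{proof}[Proof of Theorem~\ref{thm4}]
We may assume that $b=1$. Write $\mathcal V(\eps,L,M)$ for $\Risk_{n,q}^q$ at noise level $\eps$, and fix arbitrary $\eps_0,L_0,M_0>0$.

We first note that $\mathcal V(\eps_0,L_0,M_0)$ is the supremum of the Bayes risks of finitely supported priors. Indeed, it suffices to consider estimators supported in $Q$ and bounded by $M_0$. They form a weak* compact convex subset of $L^\infty(\Prob_0\otimes dx)$, where $\Prob_0$ is the law of pure noise. The integrated risk is convex and weak* lower semicontinuous in the estimator, and linear in the prior. Under these conditions Fan's minimax theorem \cite{Fan} allows the infimum and the supremum to be exchanged.

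Let $\Pi$ be a finitely supported prior on $BV_{L_0,M_0}$, with Bayes risk $\mathcal B$ at noise level $\eps_0$. Put
\[
r=\Big(\frac{\eps L_0}{\eps_0L}\Big)^{1/(\alpha+1)},\qquad\lambda=\frac{rL}{L_0},\qquad\text{so that }\lambda r^\alpha=\frac{\eps}{\eps_0}.
\]
Pack $\lfloor1/r\rfloor^d$ cubes $x_i+rQ$ into $Q$. Let $f=\sum_i\lambda g_i((\cdot-x_i)/r)$, with $g_i$ drawn independently from $\Pi$. Then $|f|_{BV}\le\lambda L_0/r=L$, and $\|f\|_\infty\le M$ for small $\eps$.

A Gaussian shift experiment is determined by the Gram matrix of its shifts. By homogeneity of $\mu$, the experiment for $g_i$ given all other $g_{i'}$ is the original one with noise level $\eps/(\lambda r^\alpha)=\eps_0$. Every estimator thus has expected $q$-th power loss at least $\lambda^qr^d\mathcal B$ on the $i$-th cube. Hence
\[
\mathcal V(\eps,L,M)\ge(r\lfloor1/r\rfloor)^d\,\lambda^q\,\mathcal B .
\]
Since $\lambda^{\alpha+1}=\eps L^\alpha/(\eps_0L_0^\alpha)$, taking the supremum over $\Pi$ gives
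\[
\liminf_{\eps\to0}\frac{\mathcal V(\eps,L,M)}{(\eps L^\alpha)^{q/(\alpha+1)}}\ge\sup_{\eps_0,L_0,M_0}\frac{\mathcal V(\eps_0,L_0,M_0)}{(\eps_0L_0^\alpha)^{q/(\alpha+1)}}=:(A'_q)^q .
\]
The limit superior is trivially at most $(A_q')^q$, so the limit exists. It is finite by Theorem~\ref{thm1} and positive by Theorem~\ref{thm2}.
\end{proof}

\subsection{Examples}

\subsubsection{Denoising}

Let $T=id$, so that $\beta=0$, $b=1$ and $q^*=1+2/d$. Let $V_d$ be the volume of the unit ball, and let $d'=d/(d-1)$. H\"older's inequality and the isoperimetric inequality $\|h\|_{d'}\le|h|_{BV}/(dV_d^{1/d})$ give, for $h\in C_c^\infty$,
\[
\|h\|_q^q\le\|h\|_{d'}\,\|h\|_2^{2/d}\,\|h\|_\infty^{q-q^*}\le\frac{1}{dV_d^{1/d}}\,|h|_{BV}\,\|h\|_2^{2/d}\,(\osc h)^{q-q^*}.
\]
Equality holds for the indicator of a ball, which is admissible in \eqref{GN} by Lemma~\ref{lem:ext} below. Thus $A_q=1/(dV_d^{1/d})$. For $d\ge2$ and $q\ge1+2/d$, Theorem~\ref{thm3} gives
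\[
\Risk_{n,q}^q\sim\frac{L\,(2M)^{q-1-2/d}}{d}\Big(\frac{2\sigma^2\log n}{d\,V_d\,n}\Big)^{1/d}.
\]
For $d=q=2$ this is \eqref{image}.

\subsubsection{Radon transform}

Let $d\geq2$, and let $T$ be the Radon transform with values in $L^2(\R\times S^{d-1})$. The Fourier slice theorem gives $\mu(\xi)=2(2\pi)^{d-1}|\xi|^{1-d}$. So all four theorems apply, with $\beta=(d-1)/2$, and they give the asymptotics of $\Risk_{n,q}$ for every $q\in[1,\infty)$. In the plane $q^*=5/3$, and
\[
\Risk_{n,2}^2\sim A_2(2,\tfrac12)\,L\,\Big(\frac{M\sigma^2\log n}{3\pi n}\Big)^{1/3}.
\]

\subsubsection{Convolution}

Let $Tg=k*g$ on $\R^d$, where $|\F k(\xi)|\asymp(1+|\xi|)^{-\beta}$. Then $\mu=|\F k|^2$ satisfies the two bounds in Assumption~\ref{ass3}, which suffice for Theorems~\ref{thm1} and~\ref{thm2}. If in addition $|\xi|^\beta|\F k(\xi)|\to b$ at infinity, then Theorem~\ref{thm3} applies, and the sharp constant depends on the kernel only through $\beta$ and $b$.

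\section{Auxiliary analytical results}\label{sec:aux}

We use two standard facts from \cite[Ch.~3]{AFP}. The coarea formula states that $|g|_{BV}=\int\operatorname{Per}(\{g>s\})\,ds$. The relative isoperimetric inequality states that, for an open cube $I$, we have $\operatorname{Per}(E;I)\ge c\min\{|E\cap I|,|I\setminus E|\}^{1-1/d}$ whenever the minimum is positive.

\begin{proof}[Proof of Proposition~\ref{prop:int}]
We first show that
\begin{equation}\label{weak}
\tau\sum_{o^a_\omega(g)>\tau}2^{j(\alpha+1-d)}\le C_a|g|_{BV}.
\end{equation}
Let $p_\omega(s)\in[0,1/2]$ be the smaller of the proportions of $I^a_\omega$ occupied by $\{g>s\}$ and by its complement. The infimum defining $o^a_\omega$ is attained at a median, so $o^a_\omega(g)=a^d2^{-j\alpha}\int p_\omega(s)\,ds$. Put $E_{\omega,l}=\{s:2^{-l-1}<p_\omega(s)\le2^{-l}\}$. If $o_\omega^a(g)>\tau$, then by the pigeonhole principle there is $l\ge0$ with
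\[
|E_{\omega,l}|\ge c_a\,2^{l(1-1/(2d))}\,\tau2^{j\alpha}.
\]

Fix $l$ and finitely many such $\omega$, and order them from coarse to fine. We successively choose sets $S_\omega\subseteq E_{\omega,l}$ of measure $c_a'2^{l(1-1/(2d))}\tau2^{j\alpha}$, such that $S_\omega$ is disjoint from all earlier $S_{\omega'}$ with $I^a_{\omega'}\cap I^a_\omega\ne\emptyset$. This is possible for small $c_a'$, because there are at most $C_a$ such $\omega'$ at each level $j'\le j$, and $\sum_{j'\le j}2^{j'\alpha}\le C2^{j\alpha}$. The sets $I_\omega^a\times S_\omega$ are then disjoint. The two facts above give
\[
|g|_{BV}\ge\sum_\omega\int_{S_\omega}\operatorname{Per}(\{g>s\};I^a_\omega)\,ds\ge c\sum_\omega|S_\omega|\,(2^{-l}2^{-jd})^{1-1/d}\ge c\,c_a'\,2^{l/(2d)}\,\tau\sum_\omega2^{j(\alpha+1-d)} .
\]
Dividing by $2^{l/(2d)}$ and summing over $l$ proves \eqref{weak}.

The indices in part a) satisfy $\tau2^{j\alpha}\le a^dM$. At every point, the sum in a) is at most a constant times its largest term, since the heights $2^{j\alpha}$ grow geometrically. Using $\alpha q^*=\alpha+1$, we bound its $q$-th power integral by
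\[
C\sum_{o^a_\omega(g)>\tau}(\tau2^{j\alpha})^q\,2^{-jd}\le C_aM^{q-q^*}\tau^{q^*}\sum_{o^a_\omega(g)>\tau}2^{j(\alpha+1-d)}\le C_a\Gamma .
\]
The first claim in b) follows from a) and \eqref{coef}. For the second, apply the first one with $2^{-l-1}\tau$ in place of $\tau$. The terms with $2^{-l-1}\tau<|c_\omega(g)|\le2^{-l}\tau$ then have $L^q$ norm at most $C(2^{-l/\alpha}\Gamma)^{1/q}$, which is summable over $l\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diss}]
If $|g|_{BV}<\infty$, then $\int\D_jg=\|\nabla\Phi_{j+1}*g\|_1-\|\nabla\Phi_j*g\|_1$. These norms lie in $[0,|g|_{BV}]$, so the first claim follows by telescoping.

Let $g\in\Hm$ with $\D_g(\HH)<\infty$. Fix $i<j$, and put $u=\Phi_j*g$ and $k=\kappa_i*\dots*\kappa_{j-1}$. The function $u$ lies in every $H^s$, so it is smooth and tends to zero at infinity. Telescoping gives
\[
k*|\nabla u|-|k*\nabla u|=\sum_{l=i}^{j-1}\kappa_i*\dots*\kappa_{l-1}*\D_lg ,
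\]
and the integral of the right-hand side is at most $\D_g(\HH)$.

Choose a measurable unit vector field $w$ with $w\cdot(k*\nabla u)=|k*\nabla u|$. The left-hand side at $x$ equals $\int k(x-y)\big(|\nabla u(y)|-w(x)\cdot\nabla u(y)\big)dy$, and the integrand is nonnegative. Since $k$ is even, Tonelli's theorem yields
\[
\int\big(|\nabla u|-\tilde w\cdot\nabla u\big)\le\D_g(\HH),\qquad\text{where }\tilde w=k*w,\quad|\tilde w|\le1,\quad|\operatorname{div}\tilde w|\le C2^i .
\]
For $\tau>0$, the function $u_\tau=\operatorname{sign}(u)(|u|-\tau)_+$ is Lipschitz with compact support. Restricting the last integral to $\{|u|>\tau\}$ and integrating by parts, we obtain
\[
\int|\nabla u_\tau|\le\D_g(\HH)+\int\tilde w\cdot\nabla u_\tau\le\D_g(\HH)+C2^i\|u_\tau\|_1 .
\]
Let $i\to-\infty$ and then $\tau\to0$. This gives $\|\nabla\Phi_j*g\|_1\le\D_g(\HH)$. Letting $j\to\infty$ proves the claim, by lower semicontinuity of the total variation.
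\end{proof}

The proof of Proposition~\ref{prop:local} needs \eqref{GN} for a larger class of functions.

\begin{lemma}\label{lem:ext}
Inequality \eqref{GN} holds for every $h\in\Hm$ with $|h|_{BV}<\infty$ and, if $q>q^*$, with $\osc h<\infty$.
\end{lemma}

\begin{proof}
Such an $h$ is locally integrable. Mollification does not increase the right-hand side of \eqref{GN}. By Fatou's lemma we may thus assume that $h\in H^s$ and $\nabla h\in W^{s,1}$ for all $s$. Again by Fatou's lemma, it suffices to approximate $h$ by $C_c^\infty$ functions in the norm $\|\nabla\cdot\|_1+\|\cdot\|_\infty+\|\cdot\|_{\Hm}$.

Take a Schwartz function $\phi$ with $\F\phi=1$ near $0$, and put $\phi_R=R^{-d}\phi(\cdot/R)$. We claim that $h*\phi_R\to0$ in this norm as $R\to\infty$. For the last two terms this follows from $h\in L^2$ and from dominated convergence. For the first term it follows from $\int\nabla h=0$, which holds because on almost every line parallel to an axis $h$ is square integrable with integrable derivative.

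Fix an integer $l\ge\max\{1,\beta\}$. Then $h-h*\phi_R=(-\Delta)^lv$, where
\[
\F v(\xi)=\sum_{p=1}^d\frac{-i\xi_p\,(1-\F\phi(R\xi))}{|\xi|^{2l+2}}\,\F(\partial_ph)(\xi).
\]
These multipliers are smooth symbols of negative order, so their kernels are integrable. Hence $v\in W^{s,1}$ for all $s$. Finally, $C_c^\infty$ is dense in $W^{s,1}$, and for large $s$ the operator $(-\Delta)^l$ maps $W^{s,1}$ continuously into $W^{1,1}\cap L^\infty\cap\Hm$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
\textbf{Normalization.} Replace $f$ by $t^{-1}2^{-j\alpha}f(2^{-j}(\cdot+k))$ and $M$ by $t^{-1}2^{-j\alpha}M$. This turns $t$ into $1$ and $z_\omega$ into $z_0=(0,1)$. The wavelet system becomes an integer translate of the standard one. The quantities $\|G_B\|_q^q$ and $\|F_B\|_q^q$ are divided by $(t2^{j\alpha})^q2^{-jd}$, and $\D_f(B)$ is divided by $t2^{j(\alpha+1-d)}$. Since $\alpha(q^*-1)=1$, the assertion is invariant.

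For each $K$, the wavelets attached to points of $B(z_0,K)$, in all the integer translates of the system, form a finite set of functions.

Suppose that the proposition fails. Then for each integer $\nu\geq1$ there is a normalized counterexample $f_\nu$, $M_\nu$, $m_\nu\ge\nu$, with its own translate of the wavelet system, for which no $K\in[K_*,\nu]$ satisfies both a) and b). The central coefficient is large, so $M_\nu\ge c\eta$. We pass to a subsequence along which $M_\nu\to M_\infty\in(0,\infty]$.

\medskip\noindent
\textbf{The limit profile.} Let $\varphi\in H^D$ have compact support and mean zero. For large $\nu$ we have $\varphi/\|\varphi\|_{\dot H^\beta}\in\T(z_0,m_\nu)$, so $|\langle f_\nu,\varphi\rangle|\le(1+3/\nu)\|\varphi\|_{\dot H^\beta}$. Likewise, $f_\nu$ is eventually bounded as a functional on those $\varphi$ that are supported in any fixed ball. By weak compactness, a diagonal argument and the Hahn--Banach theorem, there are a subsequence and $h\in\Hm$ with
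\[
\|h\|_{\Hm}\le1,\qquad\langle f_\nu,\varphi\rangle\to\langle h,\varphi\rangle\quad\text{for all such }\varphi .
\]
Three choices of $\varphi$ give the following facts.
\begin{itemize}
\item[(i)] For each $K$, $c_{\omega'}(f_\nu)-c_{\omega'}(h)\to0$ uniformly over $z_{\omega'}\in B(z_0,4K)$. In particular $h$ is not constant, so $\D_h(\HH)>0$ by Proposition~\ref{prop:diss}.
\item[(ii)] For each $l$, $\nabla\Phi_l*f_\nu\to\nabla\Phi_l*h$ pointwise and locally boundedly. Hence $\D_{f_\nu}(B(z_0,K))\to\D_h(B(z_0,K))$ for each $K$.
\item[(iii)] Testing with differences of smooth probability densities gives $\osc h\le2M_\infty$.
\end{itemize}

\medskip\noindent
\textbf{Verification of a).} The functions $y^{\beta-d/2}\psi^e((\cdot-x)/y)$ have constant norm in $\dot H^\beta$. Their pairing with any element of $\Hm$ tends to zero as $(x,y)$ leaves every compact subset of $\HH$. This is clear if the Fourier transform of that element is smooth and compactly supported away from $0$, and it follows in general by density. So there is $K_0\ge K_*$ such that $|c_{\omega'}(h)|<\eta/2$ whenever $z_{\omega'}\notin B(z_0,K_0)$, in every translate of the system.

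By (i), for each $K\ge K_0$ and all large $\nu$, the large indices in $B(z_0,4K)$ lie in $B(z_0,K_0)$. So a) holds. Moreover, $\limsup_\nu\|G_B\|_q\le C(K_0)$ for $B=B(z_0,K)$, with a bound that does not depend on $K$.

\medskip\noindent
\textbf{Verification of b).} Suppose first that $(2M_\infty)^{q-q^*}\D_h(\HH)=\infty$. Then b) holds for a large fixed $K$ and all large $\nu$, by (ii) and the bound on $\|G_B\|_q$.

Otherwise, Proposition~\ref{prop:diss}, (iii) and Lemma~\ref{lem:ext} show that $h\in L^q$ and
\begin{equation}\label{profile}
\|h\|_q^q\le A_q(2M_\infty)^{q-q^*}\D_h(\HH).
\end{equation}
We claim that $\sum_{z_{\omega'}\in B(z_0,K)}c_{\omega'}(h)\Psi_{\omega'}\to h$ in $L^q$ as $K\to\infty$, uniformly over the translates of the system. Wavelets form an unconditional basis of $L^q$ for $1<q<\infty$ \cite{Mey}, so these partial sum operators are uniformly bounded, and it suffices to consider $h\in C_c^\infty$. In that case any part of the series at level $l$ has $L^q$ norm at most $C_h2^{-l}$ for $l\ge0$, and at most $C_h2^{ld(1-1/q)}$ for $l<0$. The nonzero terms with $|l|\le l_0$ lie in a fixed ball. This proves the claim.

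The right-hand side of \eqref{profile} is positive and finite. By the claim, (i) and (ii), we can thus fix $K\geq K_0$ such that for $B=B(z_0,K)$ and all large $\nu$
\[
\Big\|\sum_{z_{\omega'}\in B}c_{\omega'}(f_\nu)\Psi_{\omega'}\Big\|_q^q\le(A_q+\eta)(2M_\nu)^{q-q^*}\D_{f_\nu}(B).
\]
The sum differs from $G_B$ by at most $F_B$ pointwise, so b) holds.

In both cases, one fixed $K$ satisfies a) and b) for all large $\nu$ in the subsequence. This contradicts the choice of the counterexamples.
\end{proof}

\end{document}
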